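\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\spn}{\mathrm{sp}}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $M$ run through the compact congruence hyperbolic $n$-manifolds attached to a fixed quadratic form, $n\geq 3$. We prove that the special cycles span $H_j(M,\Q)$ for all $M$ exactly when $j<\frac{2n+2}{5}$ or $j>\frac{2n}{3}$. The second range is a theorem of Bergeron, Millson and Moeglin. In Part 1 we collect what is needed about theta lifts and Arthur parameters. In Part 2 we prove that the special cycles span in the first range. In Part 3 we construct, in every remaining degree, harmonic forms whose periods all vanish. The construction works in every signature. For compact quotients and trivial coefficients it proves the conjecture of Bergeron, Millson and Moeglin that their range is optimal. It also gives Hodge classes on compact orthogonal Shimura varieties that are not combinations of special cycles.
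\end{abstract}

\title[The span of the special cycles]{The span of the special cycles in the homology of arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $F$ be a totally real field and let $V$ be an anisotropic quadratic space over $F$ of dimension $m\geq 4$. Assume that $V$ has signature $(p,q)$, $pq\neq0$, at one real place $v_0$ and is positive definite at the others. Let $D$ be the space of negative $q$-planes in $V_{v_0}$. Throughout, $\Gamma$ is a torsion-free congruence subgroup of $\SO(V)(F)$ contained in $\SO_0(p,q)$, and $M_\Gamma=\Gamma\backslash D$. For a totally positive definite subspace $U\subset V$ of dimension $r$, let $D_U\subset D$ consist of the planes orthogonal to $U$, and let $\Gamma_U\subset\Gamma$ fix $U$ pointwise. Then $C_U=\Gamma_U\backslash D_U\to M_\Gamma$ is a closed orientable totally geodesic cycle of codimension $rq$, called a \emph{special cycle}.

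We begin with hyperbolic manifolds.

\begin{thm}\label{main}
Suppose $(p,q)=(n,1)$ and $0<j<n$.
\begin{enumerate}
\item If $j<\frac{2n+2}{5}$, then the special cycles of dimension $j$ span $H_j(M_\Gamma,\Q)$ for every $\Gamma$.
\item If $\frac{2n+2}{5}\leq j\leq\frac{2n}{3}$, then there is a $\Gamma$ for which they do not.
\end{enumerate}
\end{thm}

For $j>\frac{2n}{3}$ the special cycles span, by Bergeron, Millson and Moeglin \cite{BMM}. The question is therefore settled in every degree and for every $V$. The chart gives the first cases, with $\bullet$ where the special cycles span for all $\Gamma$ and $\circ$ where they do not.
\[
\begin{array}{r|ccccccccc}
n=10&\bullet&\bullet&\bullet&\bullet&\circ&\circ&\bullet&\bullet&\bullet\\
9&\bullet&\bullet&\bullet&\circ&\circ&\circ&\bullet&\bullet\\
8&\bullet&\bullet&\bullet&\circ&\circ&\bullet&\bullet\\
7&\bullet&\bullet&\bullet&\circ&\bullet&\bullet\\
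6&\bullet&\bullet&\circ&\circ&\bullet\\
5&\bullet&\bullet&\circ&\bullet\\
4&\bullet&\circ&\bullet\\
3&\bullet&\circ\\ \hline
&j=1&2&3&4&5&6&7&8&9
\end{array}
\]
For $j\geq\frac n2$ every closed totally geodesic submanifold of dimension $j$ is special (Lemma \ref{allspecial}). In particular, \emph{totally geodesic surfaces span $H_2(M_\Gamma,\Q)$ for all $\Gamma$ if and only if $n\geq5$}.

We now turn to general signature. For $1\leq k\leq\frac p2$, let $H^{k\times q}(M_\Gamma)$ be the part of $H^{kq}(M_\Gamma,\C)$ that comes from the cohomological representations with Levi subgroup $\U(1)^k\times\SO(p-2k,q)$. The main theorem of \cite{BMM} says that it is spanned by projections of special cycles if $p>2k$ and $m-1>3k$. The introduction of \cite{BMM} conjectures that this fails in all other cases. We prove the conjecture for compact quotients and trivial coefficients.

\begin{thm}\label{sharp}
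Suppose $1\leq k\leq \frac p2$, and either $p=2k$ or $m-1\leq 3k$. Then there is a $\Gamma$ for which $H^{k\times q}(M_\Gamma)$ is not spanned by the projections of the classes of special cycles.
\end{thm}

When $q=2$ the manifold $M_\Gamma$ is a projective variety of dimension $p$. The Hodge conjecture for it in codimension $k<\frac{p+1}{3}$ is proved in \cite{BMM} by means of special cycles. That approach cannot be extended to the range of the next theorem, whose first case is $p=7$, $k=3$.

\begin{thm}\label{hodge}
Suppose $q=2$ and $\frac{p+2}{3}\leq k<\frac p2$. Then for some $\Gamma$ there is a rational class of type $(k,k)$ on $M_\Gamma$ that is not a linear combination of products of special cycles with powers of the K\"ahler class.
\end{thm}

Here is where the fraction $\frac25$ comes from. Let $j\leq\frac n2$ and $a=n-2j$. The periods of a harmonic $j$-form are the Fourier coefficients of its theta lift to genus $n-j$. The lift is controlled by the standard $L$-function at $s=\frac{a+1}{2}$, and we are free to twist by a quadratic character. A summand of the Arthur parameter can make this value vanish only if its $\SL_2$-factor has dimension greater than $a$. If $j<2a+2$ there is room for just one such summand, and it comes from $\GL(2)$, so a suitable twist has a nonzero central value. If $j\geq2a+2$ there is room for two. We can then give them opposite root numbers in \emph{every} quadratic twist.

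The nonvanishing of special cycles in homology goes back to Millson and Raghunathan \cite{MiR}. The Lefschetz theorems of Bergeron and Clozel \cite{BC} move low-dimensional homology into totally geodesic submanifolds of about twice its dimension. The plan of combining Arthur's classification with the lift of Kudla and Millson \cite{KM} is that of \cite{BMM}. That paper also gives evidence for its conjecture, including an example for Bianchi manifolds. Twisting to force a nonzero theta lift is a familiar device, used for $\OO(3,1)$ in \cite{HST}. Our archimedean step rests on the computation by Bergeron, Millson and Ralston \cite{BMR} of the cohomology of the Weil representation of $\SO(n,1)$, which we use in genus greater than $\frac n2$. A Hodge class outside the span of the special cycles, on a noncompact variety for $\SO(2,26)$, is announced in \cite{Mo}. It is attached to a residual representation and is unrelated to ours.

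As in \cite{BMM}, our results depend on Arthur's classification for quasi-split groups \cite{A2}. Its foundations are supplied by \cite{MW}, \cite{AGIKMS} and, for the weighted fundamental lemma, the recent preprint \cite{HD}.

Two questions are left open. For $\frac{2n+2}{5}\leq j<\frac n2$ we do not know whether the totally geodesic submanifolds that are not special supply the missing homology. Nor do we know whether the classes of Theorem \ref{hodge} are algebraic.

\part{Periods, theta lifts and Arthur parameters}

\section{The adelic manifolds}

Put $\OO=\OO(V)$ and $G=\SO(V)$, and let $\A$ be the adeles of $F$. Let $K_\infty$ be the identity component of a maximal compact subgroup of $\OO(F_\infty)$, and let $\mathfrak p$ be the complexified tangent space of $D$ at the corresponding point. For a small compact open subgroup $K\subset\OO(\A_f)$, the manifold
\[
X_K=\OO(F)\backslash\OO(\A)/K_\infty K
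\]
is a finite disjoint union of manifolds $M_\Gamma$. Every $M_\Gamma$ is covered by a component of some $X_K$. An \emph{automorphic representation} will mean an irreducible space of automorphic forms, on $\OO(\A)$ unless we say otherwise. All are cuspidal, since $V$ is anisotropic. By Matsushima's formula,
\[
\mathcal H^j=\varinjlim_K H^j(X_K,\C)=\bigoplus_\pi H^j(\pi).
\]
Here $H^j(\pi)=\Hom_{K_\infty}(\wedge^j\mathfrak p,\pi)$ if $\pi$ has the infinitesimal character of the trivial representation, and $H^j(\pi)=0$ otherwise.

Let $\mathcal N^j\subset\mathcal H^j$ consist of the classes with zero integral over every $j$-dimensional special cycle in every component. A special cycle in a finite cover maps onto a special cycle, and every special cycle arises in this way. So $\mathcal N^j$ is well defined, and \emph{the special cycles span $H_j(M_\Gamma,\Q)$ for all $\Gamma$ if and only if $\mathcal N^j=0$}.

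We count the trivial character among the quadratic ones. Let $\chi$ be a quadratic Hecke character of $F$, let $T$ be a finite set of places of even cardinality, and let $\spn$ be the spinor norm. Define an automorphic character of $\OO(\A)$ by
\[
\xi_{\chi,T}=(\chi\circ\spn)\cdot\prod_{v\in T}{\det}_v .
\]

\begin{lem}\label{stable}
The space $\mathcal N^j$ is stable under $\OO(\A_f)\times\pi_0(\OO(F_\infty))$ and under multiplication by the characters $\xi_{\chi,T}$.
\end{lem}

\begin{proof}
The group maps components to components by isometries that come from $\OO(F)$, and these permute the special cycles. Each $\xi_{\chi,T}$ is constant on the components of $X_K$ when $K$ is small.
\end{proof}

\begin{lem}\label{allspecial}
If $(p,q)=(n,1)$ and $j\geq\frac n2$, then every closed immersed totally geodesic submanifold of dimension $j$ lifts to some $D_U$.
\end{lem}

\begin{proof}
A lift spans a subspace $W\subset V_{v_0}$ of dimension $j+1>\frac m2$. Since $j\geq2$, the stabilizer of $W$ in $\Gamma$ acts irreducibly on $W\otimes\C$, by Borel's density theorem. It also acts irreducibly on each conjugate of $W\otimes\C$ under $\mathrm{Aut}(\C/F)$. Any two conjugates meet, so they are equal. Hence $W$ is defined over $F$, and we take $U=W^\perp$.
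\end{proof}

\section{Theta lifts and the standard $L$-function}

Let $\omega_r$ be the Weil representation of $\OO(\A)\times\Mp(2r,\A)$ on $\mathcal S(V(\A)^r)$, for the standard additive character, with $\OO(\A)$ acting linearly. Let $\theta_r(\pi)$ be the global theta lift of $\pi$, and let $r(\pi)$ be the least $r$ for which it is nonzero. Define $r(\pi_v)$ in the same way for the local lift, which is then nonzero for all $r\geq r(\pi_v)$. We have $r(\pi_v)\leq r(\pi)$. Let $L(s,\pi)=\prod_vL(s,\pi_v)$ be the complete standard $L$-function of \cite{LR,Ya}. Its local factors have no zeros. We use two known results.

\begin{thm}[\cite{Ra2}, \cite{Ya}, {\cite[Theorems 1.2 and 1.3]{GQT}}]\label{rallis}
Suppose $r\leq m-1$ and $r(\pi)\geq r$. Put $c=m-1-2r$ and $s_r=\frac{|c|+1}{2}$. Then $\theta_r(\pi)$ is cuspidal, and the following hold.
\begin{enumerate}
\item If $c>0$ and $\theta_r(\pi)\neq0$, then $L(s,\pi)$ has a pole at $s_r$.
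\item If $c\leq0$ and $\theta_r(\pi)\neq0$, then $L(s,\pi)$ does not vanish at $s_r$.
\item If $c<0$, $r(\pi_v)\leq r$ for all $v$, and $L(s,\pi)$ does not vanish at $s_r$, then $\theta_r(\pi)\neq0$.
\end{enumerate}
\end{thm}

In (3) the local hypothesis already implies that $L(s,\pi)$ is holomorphic at $s_r$.

\begin{thm}[\cite{SZ}]\label{conservation}
At every place, $r(\pi_v)+r(\pi_v\otimes\det)=m$.
\end{thm}

\section{Arthur parameters}\label{arthur}

Write $[b]$ for the irreducible representation of $\SL_2(\C)$ of dimension $b$. A \emph{parameter} is a formal sum $\psi=\boxplus_i\,\mu_i[b_i]$ of total dimension $2\lfloor m/2\rfloor$, where the $\mu_i$ are unitary cuspidal representations of general linear groups. It is required to be symplectic if $m$ is odd. If $m$ is even it is required to be orthogonal, with determinant the discriminant character $\chi_V$. It is \emph{discrete} if its summands are distinct and each is self-dual of this type. A parameter is determined by its Satake parameters \cite{JS2}, and
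\begin{equation}\label{Lproduct}
L^S(s,\psi\otimes\chi)=\prod_i\prod_{l=0}^{b_i-1}L^S\big(s+\tfrac{b_i-1}{2}-l,\ \mu_i\otimes\chi\big).
\end{equation}

Let $G^*$ be the quasi-split inner form of $G$. For $m$ even we use test functions that are invariant under the outer automorphism at each place, and we identify representations of $G(F_v)$ that are conjugate under $\OO(F_v)$. The next theorem is the stabilized trace formula of $G$ combined with the stable multiplicity formula \cite[\S\S3.2--3.4 and Theorem 4.1.2]{A2}. See \cite{Ta,Sh} for this step in the case of inner forms. We will not need a multiplicity formula for $G$ itself.

\begin{thm}[Arthur]\label{trace}
We have $L^2(G(F)\backslash G(\A))=\bigoplus_\psi L^2_\psi$, where the representations in $L^2_\psi$ have the Satake parameters and the infinitesimal character of $\psi$. Moreover
\begin{equation}\label{traceformula}
\mathrm{tr}\big(f\,|\,L^2_\psi\big)=\sum_{(H,\psi_H)}c(H,\psi_H)\prod_v\Theta_v^{H,\psi_H}(f_v).
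\end{equation}
The sum is finite, and runs over the elliptic endoscopic data $H$ and the parameters $\psi_H$ of $H$ that map to $\psi$. The distribution $\Theta_v^{H,\psi_H}$ is the transfer to $G(F_v)$ of the stable character attached to $\psi_{H,v}$. If $\psi$ is discrete, then $c(G^*,\psi)\neq0$.
\end{thm}

Say that $\pi$ \emph{lies over} an automorphic representation $\pi^\circ$ of $G(\A)$ if $\pi_v$ contains $\pi^\circ_v$ for all $v$. By restricting functions one sees that each $\pi$ lies over some $\pi^\circ$, and that each $\pi^\circ$ occurs in this way. So $\pi$ has a parameter $\psi$, and $\pi\otimes\xi_{\chi,T}$ has parameter $\psi\otimes\chi$. By \eqref{traceformula} and the linear independence of characters, each $\pi_v^\circ$ is a constituent of some $\Theta_v^{H,\psi_H}$.

\begin{lem}\label{exponents}
Let $\pi$ have parameter $\psi$. Suppose that all $\mu_{i,v}$ are tempered and all $b_i\leq b$. Then $L(s,\pi_v)$ is holomorphic for $\mathrm{Re}(s)>\frac{b-1}{2}$.
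\end{lem}

\begin{proof}
We compare exponents, as in \cite{BMM}. The stable character of $\psi_{H,v}$ is a combination of stable standard characters whose exponents are bounded by those of $\psi_v$ \cite[\S2.2]{A2}. Transfer commutes with parabolic induction. It takes tempered characters to combinations of tempered characters, by \cite{A1} at finite places and by Shelstad's theory at real places. The Langlands exponents of the constituents of a standard module are bounded by those of the module \cite{BW}. So the Langlands exponents of $\pi_v$ are at most $\frac{b-1}{2}$. Finally, $L(s,\pi_v)$ is a product of tempered $L$-factors shifted by these exponents, and tempered factors are holomorphic for $\mathrm{Re}(s)>0$ \cite{LR,Ya}.
\end{proof}

\begin{lem}\label{firstocc}
Let $\pi$ have parameter $\psi$, and put $c=m-1-2r(\pi)$. If $c>0$, then $1[c]$ is a summand of $\psi$. If $c<0$, then $1[-c]$ is not a summand of $\psi$.
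\end{lem}

\begin{proof}
The first nonzero lift is cuspidal. So an irreducible summand of it has a discrete parameter $\psi'$, by \cite{A2} for $m$ even and \cite[Theorem 1.1]{GI} for $m$ odd. Twist $\psi'$ by a suitable quadratic character. The unramified correspondence \cite{Ra1} then gives $\psi=\psi'\boxplus1[c]$ if $c>0$, and $\psi'=\psi\boxplus1[-c]$ if $c<0$. In the second case we use that $\psi'$ has no repeated summand.
\end{proof}

\subsection*{The real places}
For $t\in\frac12\Z$, $t>0$, let $\delta_t$ be the representation of the Weil group of $\R$ induced from $(z/|z|)^{2t}$. Suppose that $\psi$ has the infinitesimal character of the trivial representation, and let $v$ be real. The $\mu_{i,v}$ are then tempered \cite[Lemme 4.9]{Cl2}. So $\psi_v$ is a sum of terms $\delta_t[b]$ and $\epsilon[b]$, with $\epsilon\in\{1,\sgn\}$. The infinitesimal character of such a term consists of the segments of length $b$ centered at $\pm t$, respectively at $0$. These segments partition
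\begin{equation}\label{rho}
\tfrac m2-1,\ \tfrac m2-2,\ \ldots,\ 1-\tfrac m2,\quad\text{with a second $0$ if $m$ is even.}
\end{equation}
Hence $t\geq\frac{b-1}{2}$ in each term $\delta_t[b]$, and at most one term $\epsilon[b]$ has $b>1$. Except when $m$ is even and there is no term $\epsilon[b]$, we have
\begin{equation}\label{shape}
\psi_v=\delta_{t_1}[b_1]\oplus\cdots\oplus\delta_{t_e}[b_e]\oplus\epsilon[a]\ (\oplus\,\epsilon'),\qquad t_1>\cdots>t_e .
\end{equation}
Here $a=m-1-2\sum b_i\geq0$, and the character $\epsilon'$ is present exactly when $m$ is even. In the exceptional case $\det\psi_v=\sgn^{m/2}$. Since $\chi_{V,v_0}=\sgn^{m/2+q}$, that case does not occur at $v_0$ if $q$ is odd.

\begin{prop}[\cite{AJ,AMR,MR}]\label{AJ}
Suppose that $\psi_v$ has the form \eqref{shape} with infinitesimal character \eqref{rho}, and that $G(F_v)=\SO(p',q')$. Then each $\Theta_v^{H,\psi_H}$ is a combination of characters of modules $A_{\mathfrak q}$, possibly twisted by sign characters, whose Levi subgroups are
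\[
\U(p_1,q_1)\times\cdots\times\U(p_e,q_e)\times\SO\big(p'-2\textstyle\sum p_i,\ q'-2\sum q_i\big),\qquad p_i+q_i=b_i .
\]
For $H=G^*$, each of these Levi subgroups contributes with a nonzero coefficient.
\end{prop}

At a definite place the only such module is the trivial one. If $(p',q')=(n,1)$ then all $q_i$ vanish. There is then a single module, and its cohomology lies in the degrees $\sum b_i$ and $n-\sum b_i$.

\part{The spanning theorem for $j<\frac{2n+2}{5}$}

The purpose of this part is to prove Theorem \ref{main} (1). We assume $(p,q)=(n,1)$ and $1\leq j<\frac{2n+2}{5}$, and we put $r=n-j$ and $a=n-2j$. Then
\begin{equation}\label{range}
a\geq1,\qquad j<2a+2,\qquad s_r=\tfrac{a+1}{2}.
\end{equation}

\section{The local theta lift at $v_0$}

There is a unique irreducible unitary representation $J_j$ of $\SO_0(n,1)$ with cohomology in degree $j$ \cite{BW}. Its cohomology is a line in each of the degrees $j$ and $r$, and it contains $\wedge^j\C^n$ once. It has four extensions to $\OO(n,1)$, which are permuted simply transitively by the characters of that group. They are distinguished by the action of $\OO(n)\times\OO(1)$ on this copy of $\wedge^j\C^n$. Let $J$ be the extension that contains $\wedge^r\C^n\boxtimes1$. Then $J\otimes\det$ contains $\wedge^j\C^n\boxtimes\sgn$.

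Let $\mathcal P(V^k)$ be the polynomial Fock model at $v_0$. Let $\varphi_k\in\Hom_{\OO(n)}(\wedge^k\mathfrak p,\mathcal P(V^k))$ be the Kudla--Millson cocycle. Its values are fixed by $\OO(1)$. We use two facts from \cite[\S\S4--6 and \S9]{BMR}, valid for $k<n$.
\begin{itemize}
\item The $\OO(n)$-type $\wedge^\ell\C^n$ does not occur in $\mathcal P(V^k)$ if $\ell>k$.
\item Modulo coboundaries, $\Hom_{\OO(n)}(\wedge^k\mathfrak p,\mathcal P(V^k))$ equals $\mathcal R_k\varphi_k$, where $\mathcal R_k$ is the ring of $\OO(n)$-invariant polynomials on $(\C^n)^k$.
\end{itemize}
The raising operators of $\mathfrak{sp}(2k,\R)$ act on $\mathcal R_k\varphi_k$ as multiplication by the quadratic generators of $\mathcal R_k$. So this module is generated by $\varphi_k$.

\begin{lem}\label{cochain}
Let $k\in\{j,r\}$, and let $\rho$ be an extension of $J_j$ that contains $\wedge^k\C^n\boxtimes\epsilon$. Let $\sigma$ be irreducible and let $B:\mathcal P(V^k)\to\rho\otimes\sigma$ be a nonzero equivariant map. Then $B(\varphi_k)\neq0$ and $\epsilon=1$.
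\end{lem}

\begin{proof}
The map $B$ is onto, and hence so is the induced map
\[
\Hom_{\OO(n)}(\wedge^k\mathfrak p,\mathcal P(V^k))\to\Hom_{\OO(n)}(\wedge^k\mathfrak p,\rho)\otimes\sigma\neq0 .
\]
The differential of the complex of $\rho$ is zero, so this map kills coboundaries. Its image is therefore generated by $B(\varphi_k)$, which must be nonzero. The values of $B(\varphi_k)$ are fixed by $\OO(1)$, so $\epsilon=1$.
\end{proof}

\begin{prop}\label{localJ}
We have $r(J)=r$.
\end{prop}

\begin{proof}
Since $J$ contains $\wedge^r\C^n$, we have $r(J)\geq r$. By Lemma \ref{cochain} with $k=j$, we have $r(J\otimes\det)\geq j+1$. The sum of the two numbers is $n+1$ by Theorem \ref{conservation}.
\end{proof}

\section{The nonvanishing of a quadratic twist}

\begin{prop}\label{twist}
Let $\pi$ have parameter $\psi$, with $H^j(\pi)\neq0$. Let $u$ be a finite place at which $V$, $\pi$ and $\psi$ are unramified. Then there is a quadratic character $\chi$, ramified at $u$ and with any prescribed component at $v_0$, such that $L(s,\pi\otimes\xi_{\chi,T})$ does not vanish at $s=\frac{a+1}{2}$ for any $T$.
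\end{prop}

Call a summand $\mu[b]$ of $\psi$ \emph{long} if $b>a$. We first prove a lemma.

\begin{lem}\label{long}
There is at most one long summand $\mu[b]$. If there is one, then $F\neq\Q$, $\mu$ is a representation of $\GL(2)$, and at each real place $\mu_v=\delta_t$ with $t\geq\frac{b-1}{2}$. If moreover $b-a$ is odd, then $\mu$ is symplectic.
\end{lem}

\begin{proof}
At $v_0$ the parameter has the form \eqref{shape}. Proposition \ref{AJ} gives $\sum b_i=j$, so the number $a$ in \eqref{shape} is our $a$. A long summand therefore contributes only terms $\delta_t[b]$ to $\psi_{v_0}$. Each of these adds at least $a+1$ to $\sum b_i$. By \eqref{range} there is at most one such term, so there is at most one long summand and it has rank two.

If it exists, then $j\geq b\geq2$ and $m\geq6$. As $V$ is anisotropic and indefinite at $v_0$, this forces $F\neq\Q$. At a real place $\mu_v$ cannot be reducible, since $\psi_v$ would then have two terms $\epsilon[b]$ with $b>1$. Finally, $\mu[b]$ is the only summand with this $b$. So it is self-dual of the type of $\psi$, which is symplectic if $a$ is even and orthogonal if $a$ is odd. For $b-a$ odd this makes $\mu$ symplectic.
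\end{proof}

\begin{proof}[Proof of Proposition \ref{twist}]
Let $S_0$ be a finite set of finite places, not containing $u$, outside which $V$, $\pi$ and $\psi$ are unramified. Let $S$ consist of $S_0$, the real places, and the places where $\chi$ or $\xi_{\chi,T}$ ramifies. Local factors have no zeros, so it suffices to show that no factor of \eqref{Lproduct} vanishes at $s=\frac{a+1}{2}$.

The factors coming from a summand that is not long are evaluated at real points $\geq1$. They do not vanish, whatever $\chi$ is \cite{JS1}. Suppose then that there is a long summand $\mu[b]$. We need $L^S(x,\mu\otimes\chi)\neq0$ for
\[
x=\tfrac{a+2-b}{2},\ \tfrac{a+4-b}{2},\ \ldots,\ \tfrac{a+b}{2}.
\]
We will choose $\chi$ so that the local factors of $\mu\otimes\chi$ at $S$ are finite at these points and the complete $L$-function is nonzero there.

At a real place the local factor is $\Gamma_\C(x+t)$. It is finite because $x+t\geq\frac{a+1}{2}$. At a finite place, $L(x,\mu_v\otimes\chi_v)$ can have a pole at a point of $\frac12\Z$ in only two cases: $\mu_v\otimes\chi_v$ is the Steinberg representation, or it is a principal series with a trivial inducing character. This excludes at most two characters $\chi_v$, out of at least four. We fix one that is not excluded, for each $v\in S_0$. We also fix the prescribed $\chi_{v_0}$ and a ramified $\chi_u$. At a place outside $S_0$ where $\chi$ ramifies, the local factor is $1$.

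The complete $L$-function is nonzero for $x\geq1$ and, by the functional equation, for $x\leq0$. There remains $x=\frac12$, which occurs only if $b-a$ is odd. In that case $\mu$ has trivial central character. For a finite place $v\notin S_0$ we have $\varepsilon(\frac12,\mu_v\otimes\chi_v)=\chi_v(-1)$. By the product formula,
\[
\varepsilon(\tfrac12,\mu\otimes\chi)=\prod_{v\in S_0\text{ or }v\mid\infty}\varepsilon(\tfrac12,\mu_v\otimes\chi_v)\,\chi_v(-1).
\]
There is a real place $v_1\neq v_0$, and $\mu_{v_1}\otimes\sgn\cong\mu_{v_1}$. So changing $\chi_{v_1}$ changes the sign of this product, and we can make it $+1$. By the theorem of Friedberg and Hoffstein \cite[Theorem B]{FH}, there is then a quadratic $\chi$ with the chosen local components such that $L(\frac12,\mu\otimes\chi)\neq0$.
\end{proof}

\section{Proof of Theorem \ref{main} (1)}

Suppose that $\mathcal N^j\neq0$. Each nonzero $H^j(\pi)$ is an irreducible module for the group $\OO(\A_f)\times\pi_0(\OO(F_\infty))$, and this module determines the isomorphism class of $\pi$. By Lemma \ref{stable} there is therefore a $\pi$ with $0\neq H^j(\pi)\subset\mathcal N^j$. The same inclusion holds for each twist $\pi\otimes\xi_{\chi,T}$.

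Choose an odd finite place $u$ at which $V$ is split and $V$, $\pi$ and $\psi$ are unramified. Take $\chi$ from Proposition \ref{twist}, with $\chi_{v_0}$ chosen so that the component of $\pi'=\pi\otimes(\chi\circ\spn)$ at $v_0$ is $J$ or $J\otimes\det$.

\begin{lem}\label{signs}
There is a $T$ such that $\Pi=\pi\otimes\xi_{\chi,T}$ has component $J$ at $v_0$, is trivial at the other real places, and has $r(\Pi_v)\leq r$ for all $v$.
\end{lem}

\begin{proof}
At a definite place $\pi'_v$ is trivial or $\det$. So the conditions at the real places tell us which of them to put in $T$. The inequality at $v_0$ is Proposition \ref{localJ}.

At a finite place, one of $\pi'_v$ and $\pi'_v\otimes\det$ has first occurrence at most $\frac m2\leq r$, by Theorem \ref{conservation}. At almost all places $\pi'_v$ itself has a nonzero lift in genus $r$, because the normalized doubling integral is nonzero on unramified data \cite{Ya,GQT}. This gives a finite set $T$. To correct its parity, it suffices to show that both choices work at $u$.

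The cuspidal supports of $\pi'_u$ and $\pi'_u\otimes\det$ contain $\lfloor m/2\rfloor$ characters of $\GL(1)$, and all are ramified. Since $j<\lfloor m/2\rfloor$, the cuspidal support of a representation that occurs in genus $j$ contains the unramified character $|\cdot|^{\pm(m/2-j-1)}$ \cite{Ku}. So both first occurrences are at least $j+1$. By Theorem \ref{conservation} both are at most $m-j-1=r$.
\end{proof}

By Proposition \ref{localJ} we have $r(\Pi)\geq r$. Theorem \ref{rallis} (3) now shows that $\theta_r(\Pi)$ is nonzero and cuspidal. Project it onto an irreducible summand $\sigma$. We obtain a nonzero equivariant map $\omega_r\otimes\Pi\to\sigma$.

At a real place the space of such local maps is a line \cite{Ho}. So our map is the tensor product of local maps at the real places with a map at the finite places. At a definite place the local map is nonzero on the Gaussian, which generates the $\OO(m)$-invariants. At $v_0$ we regard the local map as a map $\mathcal P(V^r)\to J\otimes\sigma_{v_0}$, since $J$ is self-dual. By Lemma \ref{cochain} it sends $\varphi_r$ to the tensor product of a generator of the degree $r$ cohomology of $J$ with a nonzero vector. That generator pairs nontrivially with the cohomology in degree $j$. Hence there are $\eta\in H^j(\Pi)$ and $\phi\in\mathcal S(V(\A_f)^r)$ such that
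\begin{equation}\label{KMlift}
\int_{X_K}\theta(\varphi_r\otimes\varphi_0\otimes\phi)\wedge\eta\neq0
\end{equation}
as a function on $\Mp(2r,\A)$. Here $\varphi_0$ is the Gaussian at the definite places.

By Kudla and Millson \cite[Theorems 1 and 2]{KM}, the integral \eqref{KMlift} defines a holomorphic Hilbert--Siegel modular form. Its Fourier coefficients at totally positive definite matrices are linear combinations of periods of $\eta$ over special cycles. Its other coefficients vanish because $q=1$. Since $\eta\in\mathcal N^j$, the integral is zero for every $\phi$. This contradiction proves that $\mathcal N^j=0$. \qed

\part{Harmonic forms with vanishing periods}

The purpose of this part is to prove Theorem \ref{main} (2) and Theorems \ref{sharp} and \ref{hodge}. The signature is again $(p,q)$.

\section{From periods to theta lifts}

\begin{prop}\label{period}
Let $1\leq r<p$, $m-r\geq3$ and $j=(p-r)q$. If $H^j(\pi)\not\subset\mathcal N^j$, then $r(\pi\otimes\xi)\leq r$ for some $\xi=\xi_{\chi,T}$. If $q=1$ we may take $r(\pi\otimes\xi)=r$.
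\end{prop}

\begin{proof}
Let $\eta\in H^j(\pi)$ have a nonzero period over $C_U$. After translating $\eta$ and moving the base point, we may assume that $C_U$ lies in the identity component and passes through the base point. Let $f\in\pi$ be the value of $\eta$ on the tangent $j$-vector of $D_U$. Put $\OO_U=\OO(U^\perp)$ and $\Spin_U=\Spin(U^\perp)$. For $h\in\OO_U(\A)$ define
\[
\Phi(h)=\int_{\Spin_U(F)\backslash\Spin_U(\A)}f(h'h)\,dh'.
\]
By strong approximation, $\Phi(1)$ is a nonzero multiple of the period.

The function $\Phi$ factors through $\OO_U(\A)/N$, where $N$ is the product of $\OO_U(F)$ and the image of $\Spin_U(\A)$. Since $\dim U^\perp\geq3$, every element of $F^\times$ that is positive at the definite places is the spinor norm of a rotation of $U^\perp$ \cite[101:8]{OM}. It follows that $N$ is the common kernel of the characters $\xi_{\chi,T}$ on $\OO_U(\A)$. These therefore give all characters of the compact abelian group $\OO_U(\A)/N$. Some Fourier coefficient of $\Phi$ is nonzero. So for some $\xi$ we have $P(f\xi)\neq0$, where $P$ denotes the integral over $\OO_U(F)\backslash\OO_U(\A)$.

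Let $\mathbf x\in V^r$ be a basis of $U$. The Fourier coefficient of the theta lift of $f\xi$ at the Gram matrix of $\mathbf x$ unfolds to
\[
\int_{\OO_U(\A)\backslash\OO(\A)}\phi(g^{-1}\mathbf x)\,P\big(g\cdot(f\xi)\big)\,dg .
\]
The orbit of $\mathbf x$ is closed, so this is nonzero for a suitable Schwartz function $\phi$. Hence $r(\pi\otimes\xi)\leq r$.

Now let $q=1$. Identify $\mathfrak p$ with $\C^n$ so that $D_U$ is tangent to $e_{r+1},\ldots,e_n$. Write $\xi\eta=\eta_++\eta_-$, where $\eta_+$ is $\OO(n)$-equivariant on $\wedge^j\C^n$ and $\eta_-$ is $\OO(n)$-equivariant on $\wedge^j\C^n\otimes\det\cong\wedge^r\C^n$. The reflection in $e_n$ lies in $\OO_U(F_{v_0})$ and acts by $-1$ on $\eta_+(e_{r+1}\wedge\cdots\wedge e_n)$. So $P$ kills this vector, and therefore $\eta_-\neq0$. Thus $(\pi\otimes\xi)_{v_0}$ contains $\wedge^r\C^n$ and cannot occur in genus less than $r$.
\end{proof}

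\section{The existence of representations with a given parameter}

Let $v$ be a finite place. Call $\psi_v$ \emph{elliptic} if it is a sum of distinct irreducible representations $\varrho[b]$ of the type of $\psi$, where each $\varrho$ is a representation of the Weil group (so there is no monodromy). Call $\psi_v$ \emph{almost elliptic} if $m\geq6$ is even and $\psi_v=\nu\oplus\nu^{-1}\oplus\psi'$, with $\nu$ a unitary character and $\psi'$ elliptic.

\begin{prop}\label{existence}
Let $\psi$ be a discrete parameter that satisfies the following conditions.
\begin{enumerate}
\item At each real place it has the form \eqref{shape} and the infinitesimal character \eqref{rho}.
\item It is elliptic at some finite place $w$.
\item It is elliptic or almost elliptic at each finite place where $G$ is not quasi-split.
\end{enumerate}
Then for each Levi subgroup in Proposition \ref{AJ} at $v_0$, there is a $\pi$ with parameter $\psi$ that lies over the corresponding module $A_{\mathfrak q}$ at $v_0$ and over the trivial representation at the other real places.
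\end{prop}

\begin{proof}
Write $\Theta_v=\Theta_v^{G^*,\psi}$. We first show that $\Theta_v\neq0$ at every finite place. If $G$ is quasi-split at $v$, this holds because the twisted transfer of $\Theta_v$ is the twisted character of an irreducible representation of a general linear group.

Suppose that $\psi_v$ is elliptic. Exchanging the two copies of $\SL_2$ turns it into a discrete Langlands parameter. Up to sign, the stable character of $\psi_v$ is the Aubert dual of the stable character of that parameter; see \cite[\S7.1]{A2} and \cite[Appendix A]{Xu}. On regular elliptic elements Aubert duality acts by a sign. A sum of discrete series characters is not identically zero there, by the orthogonality relations. Elliptic classes transfer to every inner form. So $\Theta_v$ is nonzero on the regular elliptic set of $G(F_v)$.

Suppose that $\psi_v$ is almost elliptic. Its stable character is induced from the Levi subgroup $\GL(1)\times\SO(m-2)$. At a regular elliptic element $(t,\gamma)$ of this subgroup, its value is a nonzero multiple of $(\nu(t)+\nu(t)^{-1})\Theta_{\psi'}(\gamma)$. This is not identically zero. Since $m\geq6$ the space $V_v$ is isotropic, so these elements transfer to $G(F_v)$. Again $\Theta_v\neq0$.

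We now use a stabilizing function in the sense of Labesse \cite{La}. Choose a strongly regular elliptic stable class in $G(F_w)$ at which $\Theta_w\neq0$. Take $f_w$ supported near this class and its outer conjugate, with nonnegative orbital integrals that are constant on stable classes and not all zero. If the support is small, then $\Theta_w(f_w)\neq0$. All unstable orbital integrals of $f_w$ vanish, so its transfer to each $H\neq G^*$ is zero. Thus \eqref{traceformula} becomes
\[
\mathrm{tr}\big(f\,|\,L^2_\psi\big)=c(G^*,\psi)\prod_v\Theta_v(f_v).
\]
Fix $f_v$ with $\Theta_v(f_v)\neq0$ at the other finite places, taking the unit of the Hecke algebra at almost all of them. Both sides are now combinations of characters of $G(F_\infty)$. By Proposition \ref{AJ} the required representation occurs on the right. Hence it occurs in $L^2_\psi$.
\end{proof}

\section{Four families of parameters}\label{families}

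Fix a CM extension $E/F$ that is unramified and inert at each finite place where $G$ is not quasi-split. Choose it so that its quadratic character $\kappa$ differs from $\chi_V$. Let $\Sigma$ consist of these places and one further inert place $w$, to be specified below.

For $t\in\frac12\Z$, $t>0$, a \emph{CM form of weight $t$} will mean the automorphic induction of a unitary Hecke character $\lambda$ of $E$ with
\[
\lambda|_{\A^\times}=\kappa^{2t},\qquad\lambda_v=(z/|z|)^{\pm2t}\ \text{ for all } v\mid\infty .
\]
Such a form is cuspidal, tempered, and equal to $\delta_t$ at the real places. It is symplectic if $2t$ is odd. It is orthogonal with determinant $\kappa$ if $2t$ is even.

The product of the groups $E_v^\times/F_v^\times$ over all nonsplit places is compact and embeds in $\A_E^\times/E^\times\A^\times$. So we may change $\lambda$ at finitely many nonsplit places, subject only to its restriction to $F_v^\times$, without changing it at the other nonsplit places. For the finitely many CM forms used below, we take the conductors at each $v\in\Sigma$ to be large and pairwise different. Their local parameters at $\Sigma$ are then irreducible and distinct, and they avoid any finite set given in advance.

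\begin{lem}\label{roots}
Let $t_1,t_2\in\frac12+\Z$ be positive. There are CM forms $\mu_1,\mu_2$ of weights $t_1,t_2$ such that $L(\frac12,\mu_1)=0$ and
\[
L(\tfrac12,\mu_1\otimes\chi)\,L(\tfrac12,\mu_2\otimes\chi)=0\quad\text{for every quadratic }\chi .
\]
\end{lem}

\begin{proof}
Choose $\lambda_1$ and $\lambda_2$ to agree at all finite nonsplit places outside $\Sigma$. Put $\chi_E=\chi\circ N_{E/F}$. The root number of $\mu_i\otimes\chi$ is that of $\lambda_i\chi_E$. We compute it with an additive character of $\A_E/E$ that is trivial on $\A$. The local root numbers are then $\pm1$, and the contribution of a split place of $F$ is $1$ \cite[\S5]{GGP}.

At a finite nonsplit place outside $\Sigma$, the local root numbers for $i=1,2$ are equal. At $v\in\Sigma$, the character $\lambda_{i,v}\chi_{E,v}$ is the product of the unramified quadratic character and a character trivial on $F_v^\times$. The latter has root number $1$, by the theorem of Fr\"ohlich and Queyrut (see \cite[\S5]{GGP}). So the local root number depends only on the parity of the conductor of $\lambda_{i,v}\chi_{E,v}$. This is the conductor of $\lambda_{i,v}$, because $\lambda_{i,v}$ is highly ramified. At a real place $\chi_{E,v}=1$, and replacing $\lambda_{i,v}$ by its complex conjugate multiplies the root number by $\lambda_{i,v}(-1)=-1$.

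It follows that $\varepsilon(\frac12,\mu_1\otimes\chi)\,\varepsilon(\frac12,\mu_2\otimes\chi)$ is independent of $\chi$. Choose the sign in the exponent of $\lambda_{1,v_0}$ so that $\varepsilon(\frac12,\mu_1)=-1$. Then choose the sign for $\lambda_{2,v_0}$ so that the product is $-1$. The functional equation gives the lemma.
\end{proof}

Each of our parameters is built from a \emph{core}, as listed in the table. In (A) we put $a=n-2j$. In the other cases $1\leq k\leq\frac p2$ and $a=m-1-2k$.
\[
\begin{array}{c|l|l}
&\text{hypothesis}&\text{core}\\ \hline
\text{(A)}&q=1,\ a\geq0,\ j\geq2a+2&1[a]\boxplus\mu_1[a+1]\boxplus\mu_2[a+1]\\
\text{(B)}&q=2,\ a\geq2,\ k\geq a+1&1[a]\boxplus\mu_1[a+1]\\
\text{(C)}&2\leq a\leq k&\tau[a]\\
\text{(D)}&a=1,\text{ or }a\geq1\text{ and }p=2k&0\ (m\text{ odd}),\quad\mu_0\ (m\text{ even})
\end{array}
\]
The forms $\mu_1$ and $\mu_2$ are those of Lemma \ref{roots}, with weights $a+\frac12$ and $2a+\frac32$. The representations $\tau$ and $\mu_0$ are described below. In each case the infinitesimal character of the core is a central segment of \eqref{rho}. In the first three cases its length is $5a+4$, $3a+2$ and $3a$, which is at most $m-1$ by hypothesis.

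To obtain $\psi$, add to the core one CM form of weight $t$ for each positive entry $t$ of \eqref{rho} that is still missing. Let $l$ be the number of these forms. If $m$ is even, put $\chi_0=\chi_V\kappa^l$, and in cases (A), (B) and (C) add the summand $\chi_0$.

We need $\chi_0\neq1$ when $m$ is even and we are in case (A) with $a=1$ or in case (D). There $l\equiv\frac m2-1\pmod 2$, so $\chi_0$ is nontrivial at any definite place. If there is no definite place, then $F=\Q$, $m=4$ and $\chi_0=\chi_V\kappa\neq1$. In these cases we choose the inert place $w$ so that $\chi_{0,w}\neq1$, which is possible by Chebotarev's theorem. In all other cases $w$ is arbitrary.

For $\mu_0$ we take the two-dimensional representation of an $S_3$-extension of $F$ whose quadratic subfield is cut out by $\chi_0$. It is cuspidal and orthogonal, with determinant $\chi_0$.

For $\tau$ we take the adjoint lift to $\GL(3)$ of a Hilbert modular form of parallel weight $a+1$ that is supercuspidal at $\Sigma$ and special at one further place. Such a form exists by the limit multiplicity theorem for $\SL(2)$ \cite{Cl1}. It is not dihedral, so $\tau$ is cuspidal and orthogonal. We have $\tau_v=\delta_a\oplus\sgn$ at the real places. At $v\in\Sigma$ the parameter of $\tau_v$ is a multiplicity-free sum of orthogonal representations of the Weil group. We choose $\tau$ and $\mu_0$ before the CM forms.

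\begin{lem}\label{hypotheses}
These parameters satisfy the hypotheses of Proposition \ref{existence}.
\end{lem}

\begin{proof}
By construction $\psi$ is discrete, has the right determinant, and satisfies (1). At $v\in\Sigma$ it is elliptic, with one possible exception. The two-dimensional part $1\boxplus\chi_0$ (in case (A) with $a=1$) or $\mu_0$ (in case (D)) has the form $\nu\oplus\nu^{-1}$ when $\chi_{0,v}=1$. This does not happen at $w$. At any other $v\in\Sigma$ the group $G$ is not quasi-split, so $\chi_{V,v}=1$ and $\chi_{0,v}=\kappa_v^l$. The exception thus requires $l$ to be even. Then $m\geq6$, and $\psi_v$ is almost elliptic.
\end{proof}

\section{Proofs of the remaining theorems}

Let $\mathcal H^i_\psi\subset\mathcal H^i$ be the sum of the $H^i(\pi)$ over the representations $\pi$ with parameter $\psi$.

\begin{prop}\label{vanish}
Let $\psi$ be one of the parameters of \S\ref{families}. In case (A) we have $\mathcal H^j_\psi\subset\mathcal N^j$. In the other cases the same holds with $j=(p-k)q$.
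\end{prop}

\begin{proof}
Suppose not. Put $r=n-j$ in case (A) and $r=k$ otherwise. Then $r<p$ and $m-r\geq3$. Proposition \ref{period} gives a representation $\Pi$ with parameter $\psi\otimes\chi$, for some quadratic $\chi$, such that $r(\Pi)\leq r$.

\emph{Cases (C) and (D).} By Lemma \ref{firstocc}, $\psi$ has a summand $\chi[c]$ with $c\geq a$. But in case (D) no summand of $\psi$ comes from $\GL(1)$. In case (C) the only possible one is $\chi_0[1]$, and $a\geq2$. This is a contradiction.

In the two remaining cases all the cuspidal constituents of $\psi$ are tempered and all $b_i\leq a+1$. By Lemma \ref{exponents} the local factors of $L(s,\Pi)$ are holomorphic at $s=\frac{a+1}{2}$. So $L(s,\Pi)$ has the same order there as the product \eqref{Lproduct}.

\emph{Case (B).} Lemma \ref{firstocc} gives $\chi=1$ and $r(\Pi)=k$. By Theorem \ref{rallis} (1), $L(s,\Pi)$ has a pole at $\frac{a+1}{2}$. The only factor of \eqref{Lproduct} with a pole there is $\zeta^S(s-\frac{a-1}{2})$, and that pole is simple. It is cancelled by the zero of $L^S(s-\frac a2,\mu_1)$. This is a contradiction.

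\emph{Case (A).} Here $r(\Pi)=r$ and $m-1-2r=-a$. If $a>0$, Lemma \ref{firstocc} says that $\chi[a]$ is not a summand of $\psi$. So $\chi\neq1$, and also $\chi\neq\chi_0$ if $a=1$. Therefore, for every $a\geq0$, each factor of \eqref{Lproduct} is holomorphic at $\frac{a+1}{2}$. Two of the factors are $L^S(s-\frac a2,\mu_1\otimes\chi)$ and $L^S(s-\frac a2,\mu_2\otimes\chi)$. One of them vanishes there, by Lemma \ref{roots}. This contradicts Theorem \ref{rallis} (2).
\end{proof}

The Poincar\'e pairing respects the decomposition by parameters, because parameters are self-dual. So Proposition \ref{vanish} says that the special cycles of the given dimension have zero component in $\mathcal H^\bullet_\psi$.

\begin{proof}[Proof of Theorem \ref{main} (2) for $j\leq\frac n2$]
The inequality $j\geq\frac{2n+2}{5}$ is the same as $j\geq2a+2$, so we may take $\psi$ of type (A). At $v_0$ we have $\sum b_i=j$. Proposition \ref{existence} then gives $\mathcal H^j_\psi\neq0$, and Proposition \ref{vanish} gives $\mathcal N^j\neq0$.
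\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
If $a=0$, then $q=1$ and $k=\frac n2\geq2$, and we have just treated this case. Otherwise the hypothesis of the theorem puts us in case (C) or case (D). In case (C), and in case (D) with $a=1$, take the Levi subgroup with all $q_i=0$. In case (D) with $p=2k$, take $\U(1,0)$ for the first $k$ factors and $\U(0,1)$ for the others.

A module $A_{\mathfrak q}$ depends only on the noncompact roots in the nilradical of $\mathfrak q$. So in each case our module is the one with Levi subgroup $\U(1)^k\times\SO(p-2k,q)$. By Proposition \ref{existence}, $H^{k\times q}(X_K)$ has a nonzero $\psi$-component for small $K$. By Proposition \ref{vanish}, the projections of the special cycles have none. Spanning therefore fails on some component of $X_K$.
\end{proof}

Taking $q=1$ and $k=n-j$ in Theorem \ref{sharp} gives Theorem \ref{main} (2) for $\frac n2<j\leq\frac{2n}{3}$. This completes the proof of Theorem \ref{main}.

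\begin{proof}[Proof of Theorem \ref{hodge}]
The hypothesis says that $a=p+1-2k\geq2$ and $k\geq a+1$, so we may take $\psi$ of type (B). We list the modules of Proposition \ref{AJ} at $v_0$.
\begin{itemize}
\item If all $q_i=0$, the cohomology has types $(k+i,k+i)$ with $0\leq i\leq p-2k$.
\item If the Levi subgroup has a factor $\U(a,1)$, the cohomology lies in the odd degrees $p-a+2i=2k-1+2i$.
\item If it has a factor $\U(0,1)$, the cohomology lies in degree $p>2k$.
\end{itemize}
Hence $\mathcal H^{2k}_\psi$ has pure type $(k,k)$, and $\mathcal H^{2i}_\psi=0$ for $i<k$. By Proposition \ref{existence} we may fix $K$ with $H^{2k}(X_K)_\psi\neq0$.

The unramified Hecke algebra acts on $H^{2k}(X_K,\Q)$. The coefficients of the characteristic polynomials of the Satake parameters of $\psi\otimes|\cdot|^{m/2}$ are eigenvalues of rational Hecke operators. Now $\psi\otimes|\cdot|^{m/2}$ is an isobaric sum of algebraic Hecke characters of $F$ and inductions of algebraic Hecke characters of $E$. So each $\mathrm{Aut}(\C)$-conjugate of the Hecke eigensystem of $\psi$ belongs to a parameter $\psi'$ obtained by conjugating these characters. This parameter has summands of the same ranks, with the same $b_i$. The list above applies to it, so $H^{2k}(X_K)_{\psi'}$ also has type $(k,k)$.

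The sum $W$ of the spaces $H^{2k}(X_K)_{\psi'}$ is therefore defined over $\Q$, and it is spanned by rational classes of type $(k,k)$. One of these has a nonzero $\psi$-component. The special cycles of codimension $k$ have zero $\psi$-component, by Proposition \ref{vanish}. So do the products of special cycles of smaller codimension with powers of the K\"ahler class, since $\mathcal H^{2i}_\psi=0$ for $i<k$. Restricting our class to a suitable component of $X_K$ proves the theorem.
\end{proof}

\end{document}
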